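\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\renewcommand{\P}{\mathbb P}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\bA}{\mathbf A}
\newcommand{\bT}{\mathbf T}
\newcommand{\bk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\pD}{{}^pD}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
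\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title[On the Manin conjecture for conic bundle surfaces]
{On the Manin conjecture for conic bundle surfaces over $\Fq(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Manin conjecture describes the number of rational points of bounded height on a variety
with big anticanonical class. For conic bundle surfaces with many non-split fibres even the
expected lower bound is an open problem. Let $X$ be a conic bundle surface over $\Fq(t)$ with
arbitrarily many singular fibres, and let $q$ be odd and large in terms of the degrees of the
data defining those fibres. We prove Peyre's asymptotic formula, with equidistribution, in an
open cone of heights. The expected lower bound follows. For Ch\^atelet surfaces of arbitrary
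degree we prove the whole conjecture, with Peyre's constant.
\end{abstract}

\maketitle

\section{Main results}\label{Introduction}

The surveys \cite{LT} and \cite{Ta1} describe the present state of the Manin conjecture over
function fields. For the history of the case of conic bundles see \cite{FLS}.

Recall that a \emph{conic bundle surface} over a field $K$ of characteristic different from $2$
is a smooth projective surface $X$ with a morphism $\pi\colon X\to\P^1_K$ whose fibres are
plane conics. A singular fibre is \emph{split} if each of its two lines is defined over the
residue field. Suppose that $K$ is a global field and that $X(K)\neq\emptyset$. The Manin
conjecture predicts that, if $-K_X$ is big, there are about $B(\log B)^{\rho-1}$ rational
points of anticanonical height at most $B$ outside an exceptional set. Here $\rho$ is the rank
of $\Pic X$. Peyre predicts the leading constant \cite{Pe1}, and also the number of points when
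several heights are prescribed at once \cite{Pe2}.

Over number fields, Frei, Loughran and Sofos \cite{FLS} prove the lower bound of this order
when the non-split fibres have total degree at most $3$. They reduce the general case to a
conjecture of \cite{FS} on divisor sums over values of binary forms. The classical treatment of
such sums stops at degree $4$ \cite{Da}; in that degree it leads to the Manin conjecture for
certain Ch\^atelet surfaces \cite{BBP}. For an arbitrary number of singular fibres, all lying
over rational points of $\P^1_{\mathbb Q}$, existence and approximation of rational points
are treated in \cite{BMS}.

Over $\Fq(t)$, versions of the conjecture are proved in \cite{BFG} for split quintic del Pezzo
surfaces and, for large $q$, in \cite{DLTT} for constant split quartic ones. Certain quartic
del Pezzo fibrations are treated in \cite{Ta2}.

{\bf Our goal is Theorem \ref{MainThm}, which allows arbitrarily many singular fibres,
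with arbitrary residue fields.} We fix the following notation.

\smallskip\noindent
$q$ is odd, $K=\Fq(t)$, $\bA$ is the ring of ad\`eles, and $q_v=q^{\deg v}$ for a place $v$;\\
$\pi\colon X\to\P^1_K$ is a conic bundle surface with at least two geometric singular fibres,
and $x$ is a coordinate on $\P^1_K$ for which the fibre over $\infty$ is smooth;\\
$P_i$, $i\in I$, are the closed points with singular fibre; $K_i=K(a_i)$ is the residue field
of $P_i$, where $a_i$ is the value of $x$; it is separable over $K$, of degree $n_i$;\\
$K_i(\sqrt{\delta_i})$ is the field of definition of the two lines over $P_i$, and $\chi_i$ is
the corresponding Hecke character of $K_i$;\\
$I_0=\{i:\chi_i=1\}$, $I_1=I-I_0$ and $r=\#I_0$, so that $\rho=r+2$.

\smallskip
We say that $X$ has \emph{size at most $n$} if there are forms $F_i,G_i$ on
$\P^1_{\Fq}\times\P^1_{\Fq}$ with the following properties: $F_i$ cuts out the closure of
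$P_i$; $G_i$ has even bidegree and represents $\delta_i$ modulo squares; and $\prod F_iG_i$
has degree at most $n$ in each pair of variables.

Fix an adelic metric on $\omega_X^{-1}$ whose $v$-adic norms take their non-zero values in
$q_v^{\mathbb Z}$, for instance one given by a model. Write $q^{h(P)}$ for the height of
$P\in X(K)$, and $e(P)$ for the degree of the rational function $\pi(P)$. The Artin
$L$-function of the geometric Picard group is $L(s)=\zeta_K(s)^2\prod_iL(s,\chi_i)$. An
asterisk on an $L$-function denotes its leading coefficient at $s=1$ with respect to the
parameter $1-q^{1-s}$. Peyre's Tamagawa measure on $X(\bA)$ is
\[
 \tau=q^2L^*\prod_vL_v(1)^{-1}\omega_v,
\]
where $\omega_v$ is the measure on $X(K_v)$ given by the metric and by
$\operatorname{vol}\cO_v=1$.

For $J\subset I_1$ put
\[
 \delta_J=\prod_{i\in J}N_{K_i/K}\delta_i,\qquad
 \cA_J=\sum_{i\in J}\operatorname{cores}_{K_i/K}(\delta_i,x-a_i).
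\]
Let $\cB$ be the set of those $J$ for which $\delta_J$ is a square. For $J\in\cB$ the only
residues of $\cA_J$ on $\P^1_K$ are the $\delta_i$ at the $P_i$, $i\in J$. Hence
$\pi^*\cA_J\in\Br X$. Let $X(\bA)^{\cB}$ be the open and closed set of adelic points
orthogonal to all these classes. For a locally constant function $\Phi$ on $X(\bA)$ put
\[
 N_\Phi(e,h)=\sum_{\substack{P\in X(K)\\ e(P)=e,\ h(P)=h}}\Phi(P),\qquad
 c(\Phi)=\frac{\#\cB}{2}\prod_{i\in I_0}n_i\int_{X(\bA)^{\cB}}\Phi\,d\tau .
\]

\begin{thm}\label{MainThm}
For every $n$ there is a number $q_0(n)$ with the following property. Suppose that $X$ has
size at most $n$ and that $q\geq q_0(n)$. Then there is $\gamma=\gamma(X)$ such that for every
locally constant $\Phi$
\[
 \frac14\sum_{a,b\in\{0,1\}}\frac{N_\Phi(e+a,h+b)}{q^{h+b}}=c(\Phi)\,e^{r}+O(e^{r-1})
\]
as $e\to\infty$, uniformly in $h\geq\gamma e$.
\end{thm}

The average over $a$ and $b$ removes the dependence on the parities of $e$ and $h$.

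\begin{cor}\label{Cor}
Under the hypotheses of Theorem \ref{MainThm} the following hold.
\par
(i) If $X(K)\ne\emptyset$, then every dense open subset of $X$ contains
$\gg B(\log B)^{\rho-1}$ rational points of height at most $B$, for all large $B$.
\par
(ii) The set $X(K)$ is dense in the Brauer--Manin set $X(\bA)^{\Br}$.
\end{cor}

By a \emph{Ch\^atelet surface} we mean the conic bundle surface
$y_1^2-ay_2^2=f(z_0,z_1)y_0^2$, where $a\in K$ is not a square and $f$ is a separable binary
form of any positive even degree. Let $U$ be the complement of the curve $y_0=0$ and of the
singular fibres.

\begin{thm}[The Manin conjecture for Ch\^atelet surfaces]\label{Chatelet}
Let $X$ be a Ch\^atelet surface of size at most $n$, and let $q\geq q_0(n)$. Let $N(h)$ be the
number of points $P\in U(K)$ with $h(P)=h$. Then
\[
 \frac12\Bigl(\frac{N(h)}{q^h}+\frac{N(h+1)}{q^{h+1}}\Bigr)
 =\frac{c(1)}{\rho-1}\Bigl(\frac h2\Bigr)^{\rho-1}+O(h^{\rho-2}).
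\]
\end{thm}

\begin{rem}
These are the constants predicted by Peyre. He expects $\beta\tau(X(\bA)^{\Br})q^h$ points for
each element of $(\Pic X)^\vee$ far inside the nef cone, where $\beta$ is the order of
$H^1(K,\Pic X_{K^{\rm sep}})$. Suppose that $X(K)\neq\emptyset$. If $I_1\ne\emptyset$, then
$\#\cB=2\beta$ (see \cite[Section 11.3]{CTS}), and about $\prod_{I_0}n_ie$ classes have given
$e$ and $h$. If $I_1=\emptyset$, then $\#\cB=\beta=1$, and on average there are half as many
classes. For a Ch\^atelet surface the nef cone projects onto the region $0\leq2e\leq h$.

For a general conic bundle we do {\bf not} prove the whole Manin conjecture, since the points
with $h(P)<\gamma e(P)$ are not counted. Nothing is claimed for small $q$ or for number fields.
\end{rem}

For a smooth fibre $X_x$, $x\in\P^1(K)$, let $\tau_x$ be the Tamagawa measure of $X_x$. It is
taken for the metric on $\omega_{X/\P^1}^{-1}=\omega_X^{-1}\otimes\pi^*\cO(-2)$, with the
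standard metric on $\cO(2)$. Theorems \ref{MainThm} and \ref{Chatelet} rest on the next result.

\begin{thm}[Summation over the fibres]\label{Fibres}
Under the hypotheses of Theorem \ref{MainThm} there is a constant $c'(\Phi)$ such that
\[
 q^{-2e}\sum_{\deg x=e}\tau_x(\Phi)=\bigl(2c(\Phi)+(-1)^ec'(\Phi)\bigr)e^r+O(e^{r-1}).
\]
\end{thm}

The left side is a divisor sum over the values of a binary form of degree $\sum n_i$. Linear
algebra handles the very small divisors and the very large ones. All other divisors are
controlled by a vanishing theorem, which requires some further notation.

\begin{notation}\label{Geom}
The ground field is now algebraically closed, of odd characteristic. Let $\Gamma$ be a smooth
projective curve with connected components $\Gamma_j$. Let
$(t,\alpha)\colon\Gamma\to\P^1\times\P^1$ be a morphism such that $t$ is finite, of degree at
least $2$ and at most $n$. Put $V_e=H^0(\P^1,\cO(e))$. For $z=(z_0,z_1)\in V_e^2$ put
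\[
 \ell(z)=z_0\alpha_1-z_1\alpha_0\in H^0(\Gamma,t^*\cO(e)\otimes\alpha^*\cO(1)),
\]
and let $F(z)$ be the norm of $\ell(z)$ under $t$.

An \emph{admissible class} is an affine space $A=\{z\in V_e^2:z\equiv\xi \bmod\fm\}$, where
$\fm$ is an effective divisor on $\P^1$ of degree $\mu$, $1\leq\mu\leq e$, such that
\par
(i) $t$ is \'etale and $(t,\alpha)$ is injective on $\Gamma^\circ=\Gamma-t^{-1}(\fm)$;
\par
(ii) $\ord_vF(z)<\ord_v\fm$ for all $z\in A$ and all points $v$ of $\fm$.
\par\noindent
Its dimension is $d=2(e+1-\mu)$. For $z\in A$ one has $\dv\ell(z)=M+Z(z)$, where $M$ is a
fixed divisor over $\fm$ and $Z(z)$ lies on $\Gamma^\circ$. Let $Z_j(z)$ be the part of $Z(z)$
on $\Gamma_j$, and let $N_j$ be its degree. A \emph{base point} of $z$ is a common zero of
$z_0$ and $z_1$ outside $\fm$. Let $A^\circ\subset A$ be the set of $z$ without base points.

Sheaves have coefficients in $\overline{\mathbb Q}_l$. Fix a rank one local system $\chi$ on
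$\Gamma^\circ$ with $\chi^2$ trivial. Let $\chi^{(k)}$ be the rank one local system on
$\Sym^k\Gamma_j^\circ$ descended from $\chi^{\boxtimes k}$. Let $\cF_{j,k}$ be its direct image
under the finite map
\[
 Y_{j,k}=\{(z,D):z\in A,\ 0\leq D\leq Z_j(z),\ \deg D=k\}\longrightarrow A .
\]
If $\chi$ is trivial on $\Gamma_j^\circ$, then Young's rule gives
\begin{equation}\label{Young}
 \cF_{j,k}=\bigoplus_{0\leq b\leq\min(k,N_j-k)}\cS_{j,b}.
\end{equation}
Here $\cS_{j,b}$ is the pull-back of the sheaf on $\Sym^{N_j}\Gamma_j$ attached to the
irreducible representation $(N_j-b,b)$ of the symmetric group.

A \emph{standard sheaf} on $A$ is a product $\cG=\bigotimes_j\cG_j$. The factor $\cG_j$ is some
$\cS_{j,b}$ if $\chi$ is trivial on $\Gamma_j^\circ$, and some $\cF_{j,k}$ otherwise. Put
\[
 \depth\cS_{j,b}=b,\quad \depth\cF_{j,k}=\min(k,N_j-k),\quad \depth\cG=\max_j\depth\cG_j .
\]
Finally, put $\eta=1/(8n)$ and $\kappa=12n$.
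\end{notation}

\begin{thm}[Vanishing in high degrees]\label{Vanishing}
Let $\cG$ be a standard sheaf on an admissible class $A$. Let $m\geq0$ be an integer such that
\begin{equation}\label{range}
 \mu+\kappa(m+1)\leq\min(\depth\cG,\ \eta e).
\end{equation}
Then $H_c^{2d-m}(A^\circ,\cG)=0$.
\end{thm}

We obtain it by duality from the following statement.

\begin{prop}[Vanishing in low degrees]\label{Low}
Under the hypotheses of Theorem \ref{Vanishing} one has $H^m(A,\cG)=0$.
\end{prop}

The proof of Proposition \ref{Low} modifies the divisor $D$ at one auxiliary point $P$. This
identifies a divisor on $Y_{j,k}$ with a divisor on $Y_{j,k-1}$, and both divisors satisfy a
weak Lefschetz theorem.

Several of our tools are borrowed. Sums of factorization functions are studied by means of
vanishing theorems in \cite{HM} and \cite{Sa}. The use of Katz's bound for Betti numbers to
treat a fixed large $q$ follows \cite{Sa} and \cite{DLTT}. Lemma \ref{Split} is modelled on
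Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Dr}. The passage from rational points
to divisor sums follows the strategy of \cite{FLS}.

Here is the plan. Section \ref{Lemmas} contains two lemmas on the family of divisors $Z(z)$.
Proposition \ref{Low}, Theorem \ref{Vanishing} and Theorem \ref{Fibres} are proved in Sections
\ref{sLow}, \ref{sVanishing} and \ref{sFibres} respectively. Section \ref{sMain} derives
Theorem \ref{Chatelet}, and then Theorem \ref{MainThm} with its corollary.

\section{Two lemmas}\label{Lemmas}

In Sections \ref{Lemmas}--\ref{sVanishing} we use Notation \ref{Geom}. We suppose that
$\mu\leq\eta e$, as is implied by \eqref{range}. Put
\[
 \widehat A=\{(c,z)\in\mathbb A^1\times V_e^2: z\equiv c\xi\bmod\fm\}.
\]
Since $z$ determines $c$, this is a linear subspace of $V_e^2$. Its projectivization $\bar A$
contains $A$ as the open set $c\neq0$.

Call $z\in\widehat A$ \emph{good} if $F(z)\neq0$ and $\sum_v\ord_vF(z)\leq e/2$, where $v$ runs
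over the points that lie in $\fm$ or are multiple zeros of $F(z)$. This is an open condition.
The other $z$ are called \emph{bad}.

\begin{lem}\label{Dim}
(i) For an effective divisor $D$ on $\Gamma$, the set of $z\in A$ with $D\leq Z(z)$ has
codimension at least $\min(\deg D/n,\ e+1-\mu)$.
\par
(ii) The bad loci in $A$ and in $\bar A$ have codimension at least $2(\eta e-\mu)$.
\par
(iii) Let $\nu(z)$ be the sum of $\ord_vF(z)$ over the base points $v$ of $z$. The set of good
$z\in A$ with $\nu(z)=\nu$ has codimension at least $\nu/(2n)$.
\par
(iv) The divisor $Z(z)$ is reduced at the generic point of $A$, and at the generic point of
every divisor contained in $A-A^\circ$.
\end{lem}

\begin{proof}
The condition $\ell(z)|_D=0$ defines a subsheaf of $\cO_{\P^1}^2$. Let $\lambda(D)$ be its
colength. The quotient embeds in the direct image of a line bundle on $D$, and generates that
line bundle over $\cO_\Gamma$. Hence
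\[
 \deg D/n\leq\lambda(D)\leq\deg D .
\]
If $D$ has degree at least $2$ and lies over one point outside $\fm$, then $\lambda(D)\geq2$,
by condition (i) of Notation \ref{Geom}. A subsheaf of colength $\lambda$ contains
$\cO(-\lambda)^2$. So it imposes $\lambda$ independent conditions on $V_e^2$ if
$\lambda\leq e+1$. It does so on $A$ if the quotient is supported outside $\fm$ and
$\lambda\leq e+1-\mu$. Enlarging the subsheaf if necessary, we get (i).

Let $z$ be bad. Then $\ell(z)$ vanishes on a divisor $D$ with $e/2<\deg D\leq e/2+2$ which has
degree at least $2$ over each point of $t(D)$ outside $\fm$. If there are $b$ such points, then
$D$ moves in a family of dimension $b\leq\lambda(D)/2$. So the bad $z$ have codimension at
least $e/(4n)=2\eta e$ in $V_e^2$. This gives (ii).

For (iii) apply the same count in $A$ to the part $D$ of $Z(z)$ over the base points. It has
degree $\nu\leq e/2$, and degree at least $2$ over each base point.

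A double point of $Z(z)$ imposes two conditions and depends on one parameter. A double point
together with a base point imposes four conditions with two parameters, or at least three with
one parameter. This proves (iv).
\end{proof}

The second lemma says that the parts of $\dv\ell(z)$ near different points of $\P^1$ vary
independently.

\begin{lem}\label{Split}
Let $z^0\in\widehat A$ be good. Let $R$ be a set of zeros of $F(z^0)$ outside $\fm$ that
consists of all the multiple ones and at most one other. Put $\nu_v=\ord_vF(z^0)$. Then there
are an \'etale neighbourhood $\widetilde A$ of $z^0$ in $\widehat A$ and a smooth morphism
\[
 \widetilde A\longrightarrow L_\fm\times\prod_{v\in R}L_v
\]
with the following properties.
\par
(i) The function $c$ and the part of $\dv\ell(z)$ near $\fm$ are pulled back from $L_\fm$. The
part near $v\in R$ is pulled back from $L_v$. The remaining part is \'etale over
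$\widetilde A$.
\par
(ii) If $v\in R$ is not a base point of $z^0$, the resulting map $L_v\to\Sym^{\nu_v}\Gamma$ is
smooth.
\end{lem}

\begin{proof}
Choose a coordinate on $\P^1$ in which $\fm$ and $R$ are finite, and regard $\fm$ as a monic
polynomial. Put $\nu_\fm=\sum_{v\in\fm}\nu_v$. Let $L_v$ be the scheme of pairs
$(\varphi_v,\ z\bmod\varphi_v)$, where $\varphi_v$ is monic of degree $\nu_v$ and
$F(z)\equiv0\bmod\varphi_v$. Let $L_\fm$ be the scheme of triples
$(c,\varphi_\fm,\ z\bmod\fm\varphi_\fm)$, where $\varphi_\fm$ is monic of degree $\nu_\fm$,
$z\equiv c\xi\bmod\fm$ and $F(z)\equiv0\bmod\varphi_\fm$.

Let $\widetilde A$ be the scheme of points of $\widehat A$ together with such divisors
$\varphi_\fm,\varphi_v$ of $F(z)$. We work near the point where $z=z^0$,
$\varphi_v=(t-v)^{\nu_v}$ and $\varphi_\fm=\prod_{v\in\fm}(t-v)^{\nu_v}$. By Hensel's lemma
$\widetilde A$ is \'etale over $\widehat A$ there.

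Omit for a moment all the equations $F(z)\equiv0$. The polynomials $\fm\varphi_\fm$ and
$\varphi_v$ are pairwise coprime, and their total degree is at most $\mu+e/2+1\leq e+1$. By the
Chinese remainder theorem, reduction of $z$ is then a surjection of vector bundles over the
space of the $\varphi$'s. The morphism of the lemma is a base change of this one, so it is
smooth. We replace each factor by the open image of $\widetilde A$ in it.

The section $\ell(z)$ divides its norm. So the part of $\dv\ell(z)$ near $v$ is the zero scheme
of $\ell(z)$ on $\{\varphi_v=0\}\subset\Gamma$, which is defined over $L_v$. The same holds for
$\fm$. The other zeros of $F(z^0)$ are simple. This proves (i).

In case (ii) the section $\ell(z^0)$ vanishes at only one point over $v$, and $t$ is \'etale
there. On that branch the equation of $L_v$ reads $\ell(z)\equiv0\bmod\varphi_v$. Thus $L_v$ is
\'etale locally a vector bundle over the space of the $\varphi_v$, which is \'etale locally
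$\Sym^{\nu_v}\Gamma$.
\end{proof}

\section{Proof of Proposition \ref{Low}}\label{sLow}

We use the following properties of the perverse $t$-structure \cite[Sections 4.1, 4.2]{BBD}.
Let $\cK\in\pD^{\geq a}$.
\par
(P1) If the fibres of $g$ have dimension at most $b$, then $Rg_*\cK\in\pD^{\geq a-b}$.
\par
(P2) On an affine scheme, $H_c^m(\cK)=0$ for $m<a$.
\par
(P3) The restriction of $\cK$ to a locally principal closed subscheme lies in $\pD^{\geq a-1}$.
\par
(P4) If the support of $\cK$ has dimension at most $b$, then $H^m(\cK)=0$ for $m<a-b$.

\smallskip
The map $Y_{j,k}\to A$ is a base change of
$\Sym^k\Gamma_j\times\Sym^{N_j-k}\Gamma_j\to\Sym^{N_j}\Gamma_j$, a finite flat map of smooth
varieties. Hence any fibre product of the $Y_{j,k}$ over $A$ is a local complete intersection
of pure dimension $d$. A local system on such a scheme lies in $\pD^{\geq d}$
\cite[Lemma III.6.5]{KW}. So do the direct summands of its finite direct images, and in
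particular all standard sheaves.

Put $\delta=\depth\cG$ and choose $j$ with $\depth\cG_j=\delta$. Write $\cG=\cG_j\otimes\cG'$.
The sheaf $\cG_j$ is $\cS_{j,k}$ or $\cF_{j,k}$ for some $k$ with
$\delta\leq k\leq N_j-\delta$. For $b=k-1,k$ put $Y_b=Y_{j,b}$, and let $\cL_b$ be the sheaf
$\chi^{(b)}\otimes\cG'$ on $Y_b$. Then $\cL_b\in\pD^{\geq d}$ and
$H^m(Y_b,\cL_b)=H^m(A,\cF_{j,b}\otimes\cG')$.

For a point $P\in\Gamma_j^\circ$ put
\[
 Y_P=\{(z,D)\in Y_{k-1}: D+P\leq Z_j(z)\}.
\]
This is a closed subscheme of $Y_{k-1}$. It also embeds in $Y_k$ by $(z,D)\mapsto(z,D+P)$.

\begin{lem}\label{Lef}
For $b=k-1$ and for $b=k$ the restriction $H^m(Y_b,\cL_b)\to H^m(Y_P,\cL_b)$ is an isomorphism.
\end{lem}

\begin{proof}
Write $Y$ and $\cL$ for $Y_b$ and $\cL_b$. Put $E=D$ if $b=k$, and $E=Z_j(z)-D$ if $b=k-1$.
Then $\delta\leq\deg E\leq N_j-\delta+1$. The divisor $E$ gives a map
$g\colon Y\to S=\Sym^{\deg E}\Gamma_j$. The scheme $Y_P$ is the preimage of the ample divisor
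$S_P=\{E: P\in E\}$.

By Lemma \ref{Dim}(i) and \eqref{range}, the fibres of $g$ have dimension at most $d-12(m+1)$.
Apply (P1), and then (P2) on the affine variety $S-S_P$. We obtain
\begin{equation}\label{weakL}
 H^m(Y,\cL)=H^m(S,Rg_*\cL)\cong H^m(S_P,Rg_*\cL).
\end{equation}

Let $u\colon Y\to\bar Y$ be the open immersion into the closure of $Y$ in $\bar A\times S$. Let
$\iota\colon\bar Y_P\to\bar Y$ be the preimage of $S_P$, and let $u_P\colon Y_P\to\bar Y_P$ be
the inclusion. By proper base change the last group in \eqref{weakL} is
$H^m(\bar Y_P,\iota^*Ru_*\cL)$. It remains to examine the cone $\cK$ of
\[
 \iota^*Ru_*\cL\longrightarrow Ru_{P*}(\cL|_{Y_P}).
\]
By (P1) and (P3) it lies in $\pD^{\geq d-2}$.

We claim that $\cK$ vanishes over the good points of $\bar A$. Over these points $\bar Y$ is
the finite flat scheme of subdivisors $E$ of $(\dv\ell(z)-M)|_{\Gamma_j}$. Pull back to
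$\widehat A-\{0\}$, and apply Lemma \ref{Split} with $t(P)\in R$. \'Etale locally, $\bar Y$ is
then smooth over a product $L'_\fm\times\prod L'_v$ of finite covers of $L_\fm$ and the $L_v$.
The immersion $u$ is pulled back from $L'_\fm$, while $\iota$ is pulled back from $L'_{t(P)}$.
The sheaf $\cL$ is the pull-back of a direct sum of exterior products of sheaves on the
factors. The claim follows from smooth base change and the K\"unneth formula for direct images
over a field \cite[Th.\ finitude]{SGA}.

Next we bound the dimension of the part of $\bar Y$ over the bad locus. The map
$\bar Y\to\bar A$ is finite wherever $\ell(z)$ is not identically zero on $\Gamma_j$. There
Lemma \ref{Dim}(ii) gives the bound $d-2(\eta e-\mu)$.

Suppose that $\ell(z)$ is identically zero on $\Gamma_j$. Then $\Gamma_j$ is the graph of a map
$(\alpha_0:\alpha_1)$ of some degree $a$, and $N_j\leq e+a$. Moreover $c=0$, so that $z$ is a
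multiple of $\fm\cdot(\alpha_0,\alpha_1)$. These $z$ form a projective space of dimension
$e-a-\mu$. The part of $\bar Y$ over it has dimension at most
\[
 (e-a-\mu)+(N_j-\delta+1)\leq d-(\delta-\mu).
\]

By \eqref{range}, the support of $\cK$ therefore has dimension at most $d-\kappa(m+1)$. By (P4)
the cohomology of $\cK$ vanishes in all degrees $\leq m$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Low}]
Suppose first that $\chi$ is trivial on $\Gamma_j^\circ$. Then $\cL_{k-1}$ and $\cL_k$ have the
same restriction to $Y_P$. By Lemma \ref{Lef} the spaces $H^m(A,\cF_{j,k-1}\otimes\cG')$ and
$H^m(A,\cF_{j,k}\otimes\cG')$ have the same dimension. Since
$\cF_{j,k}=\cF_{j,k-1}\oplus\cS_{j,k}$, we get $H^m(A,\cG)=0$.

Suppose now that $\chi$ is non-trivial on $\Gamma_j^\circ$. Extend the ground field to an
algebraic closure of the function field of $\Gamma_j$, and let $P$ be the generic point. The
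absolute Galois group of that function field acts trivially on $H^m(Y_b,\cL_b)$, since $Y_b$
and $\cL_b$ are defined over the original ground field. Lemma \ref{Lef} gives equivariant
isomorphisms
\[
 H^m(Y_k,\cL_k)\cong H^m(Y_P,\cL_{k-1})\otimes\chi_P
 \cong H^m(Y_{k-1},\cL_{k-1})\otimes\chi_P .
\]
The action on the stalk $\chi_P$ is non-trivial. Hence $H^m(A,\cG)=H^m(Y_k,\cL_k)=0$.
\end{proof}

\section{Proof of Theorem \ref{Vanishing}}\label{sVanishing}

We argue by induction on $m$, for all admissible classes at once. The statement is trivial for
negative $m$. A subscript $g$ denotes the open subset of good points.

Write $\mathbb D=R\mathcal Hom(-,\overline{\mathbb Q}_l)$ and put $\cK=\mathbb D\cG$. By
Proposition \ref{Low} and Verdier duality, $H_c^{2d-m}(A,\cK)=0$. Since $\cG\in\pD^{\geq d}$,
\begin{equation}\label{supp}
 \dim\operatorname{supp}\cH^a\cK\leq d-a\quad\text{for all }a.
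\end{equation}
Thus on a locally closed subset of dimension $b$ the groups $H_c^*(\cK)$ vanish in degrees
above $d+b$. By Lemma \ref{Dim}(ii) we may discard the bad points:
\[
 H_c^{2d-m}(A_g,\cK)=0,\qquad H_c^{2d-m}(A^\circ,\cG)=H_c^{2d-m}(A_g^\circ,\cG).
\]

By Lemma \ref{Split}(ii), a fibre product of schemes $Y_{j,k_j}$, one for each $j$, is smooth
over the ground field at all points above $A_g^\circ$. Hence on $A_g^\circ$ the sheaf $\cG$ is,
up to a shift, the intermediate extension of a local system. That local system is self-dual, as
it has finite monodromy and is defined over $\mathbb Q$. So $\cK\cong\cG$ on $A_g^\circ$. It
is now enough to prove that
\begin{equation}\label{goal}
 H_c^{2d-m-1}(A_g-A_g^\circ,\cK)=0 .
\end{equation}

Stratify $A_g-A_g^\circ$ by the number of base points $v$, their multiplicities, and the orders
$\nu_v=\ord_vF(z)$. Let $B$ be a stratum, and put $\nu=\sum\nu_v$. If $\nu>2n(m+1)$, then $B$
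contributes nothing to \eqref{goal}, by Lemma \ref{Dim}(iii) and \eqref{supp}. So suppose that
$\nu\leq2n(m+1)$.

We may replace $B$ by the finite cover on which the base points are numbered. Indeed, up to a
universal homeomorphism this cover is \'etale, so the cohomology of $B$ is a direct summand of
that of the cover. Attach to $z\in B$ the divisor $\fm'=\fm+\sum(\nu_v+1)v$ and the class $A'$
of $z$ modulo $\fm'$. This class is admissible, and its modulus has degree
$\mu'\leq\mu+2\nu\leq\eta e$. We get a morphism from $B$ to a scheme of parameters, whose
non-empty geometric fibres are the sets $(A')^\circ_g$.

\begin{lem}\label{Restr}
The restriction of $\cH^a\cK$ to $(A')_g^\circ$ is a direct sum of standard sheaves of the
class $A'$. All of them have depth at least $\depth\cG-\nu$.
\end{lem}

\begin{proof}
Let $R_0$ be the set of points of $\fm'-\fm$. Let $\widetilde A$ be the scheme of $z\in A$
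together with monic divisors $\varphi_v$ of $F(z)$ of degree $\nu_v$, for $v\in R_0$, which are
coprime to $\fm$, to each other and to their cofactors. It is \'etale over $A$ and contains
$A'$ as the locus $\varphi_v=(t-v)^{\nu_v}$, $z\in A'$. The smooth map
$\widetilde A\to L=\prod_{R_0}L_v$ from the proof of Lemma \ref{Split} is \emph{constant} on
$A'$.

Over $\widetilde A$ the divisor $Z(z)$ is the disjoint sum of a part of degree $\nu$, pulled
back from $L$, and a remaining part. Accordingly
\[
 \cG=\bigoplus_b\cN_b\otimes\cG^b .
\]
Here $\cN_b$ is pulled back from $L$, and $\cG^b$ is formed from the remaining part in the
manner of a standard sheaf. Its restriction to $A'$ is standard. Its depth is at least
$\depth\cG-\nu$. This is clear for the factors $\cF_{j,k}$, and for the $\cS_{j,k}$ it follows
from the branching rule for symmetric groups.

Consider a point of $(A')_g^\circ$. \'Etale locally, $\cN_b$ and $\cG^b$ are pulled back from
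different factors of the product in Lemma \ref{Split}. By the K\"unneth formula the natural map
$\mathbb D\cN_b\otimes\mathbb D\cG^b\to\mathbb D(\cN_b\otimes\cG^b)$ is an isomorphism there.
On a neighbourhood of $(A')_g^\circ$ we have $\mathbb D\cG^b\cong\cG^b$, by the argument used
above for $\cG$. Finally $\mathbb D\cN_b$ is pulled back from $L$, so it is constant on $A'$.
\end{proof}

Fix $a\geq0$. Cut the parameter scheme into irreducible locally closed pieces, on each of which
$\cH^a\cK$ is either zero on all fibres or non-zero on all fibres. Let $B'\subset B$ be the
preimage of a piece of the second kind, and put $s=d-\dim B'$. By Lemma \ref{Dim}(iii) we have
$s\geq\nu/(2n)$.

A standard sheaf is non-zero wherever $Z(z)$ is reduced. By Lemmas \ref{Restr} and
\ref{Dim}(iv), the support of $\cH^a\cK$ is therefore dense in $B'$. So $a\leq s$ by
\eqref{supp}. If $s=1$, then $a=0$, because $\cG$ is lisse near the generic point of $B'$, again
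by Lemma \ref{Dim}(iv). In both cases
\[
 2s-a-1\geq s/2\geq\nu/(4n).
\]

Suppose that $H_c^{2d-m-1-a}(B',\cH^a\cK)\neq0$. By the Leray spectral sequence, $\cH^a\cK$ has
non-zero compactly supported cohomology on some fibre $(A')_g^\circ$ in degree $2\dim A'-m'$,
where
\[
 0\leq m'\leq m+1+a-2s\leq m-\nu/(4n).
\]
Since $\kappa=12n$, this gives
\[
 \mu'+\kappa(m'+1)\leq\mu+\kappa(m+1)-\nu\leq\min(\depth\cG-\nu,\ \eta e).
\]
By Lemma \ref{Restr} the induction hypothesis applies to every summand of $\cH^a\cK$ on the
fibre. The bad points of $A'$ may be discarded as before. We reach a contradiction. This proves
\eqref{goal}, and with it Theorem \ref{Vanishing}. \qed

\section{Proof of Theorem \ref{Fibres}}\label{sFibres}

We return to the surface $X$. In this section $C$ and $\epsilon$ denote positive numbers that
depend only on $n$, and may change from line to line. Implied constants may depend on $q$, $X$,
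the metric and $\Phi$. A sum over an admissible class of dimension $d$ is called
\emph{negligible} if it is $O(C^eq^{d-\epsilon e})$. We choose $q_0(n)$ so that
$Cq^{-\epsilon}<1$ for each of the finitely many pairs $(C,\epsilon)$ that occur.

Let $\Gamma_i$ be the smooth projective curve with function field $K_i$, and let $c_i$ be the
degree of its constant field over $\Fq$. We apply Notation \ref{Geom} over $\overline\Fq$ to
$\Gamma=\coprod\Gamma_i$, with $\alpha=a_i$ and $\chi=\chi_i$ on $\Gamma_i$. Then $F=\prod F_i$
up to a scalar, and $\deg F(z)\leq n(e+1)$.

Fix a finite set of places $\Sigma\ni\infty$, so large that the following holds outside
$\Sigma$. The curve $\{F=0\}$ is \'etale over the $t$-line, $a_i$ is integral, and $\delta_i$
and $G_i$ are invertible on $\Gamma_i$. The surface $X$ has a smooth conic bundle model with
discriminant $F$, which defines the metric. The function $\Phi$ does not depend on the
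components outside $\Sigma$. By linearity we may assume that $\Phi=\prod_\Sigma\Phi_v$.

All classes $A$ in this section are defined over $\Fq$, their modulus contains $\Sigma$, and
$\xi$ is non-zero at every point of the modulus. So $A^\circ$ consists of \emph{primitive} $z$,
that is, of those with no common zero on $\P^1$.

Write $c_iN_i$ for the degree of $Z(z)$ on $\Gamma_i$. For $\bk=(k_i)_{i\in I}$ put
\[
 D(A,\bk)=\sum_{z\in A^\circ(\Fq)}\ \sum_{D}\chi(D),
\]
where $D$ runs over the $\Fq$-rational divisors $0\leq D\leq Z(z)$ of degree $c_ik_i$ on
$\Gamma_i$. Call $i$ \emph{constant} if $\chi_i$ becomes trivial over $\overline\Fq$. In that
case $\chi_i$ takes the value $\zeta_i^k$ on divisors of degree $c_ik$, where $\zeta_i=1$ for
$i\in I_0$ and $\zeta_i=-1$ for $i\in I_1$.

\begin{lem}\label{Middle}
Suppose that $\mu\leq\eta e/4$. Fix $i$ and all the entries of $\bk$ other than $k_i$. Let
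$k_i$ vary in the interval $[\eta e/2,\ N_i-\eta e/2]$. If $i$ is not constant, then $D(A,\bk)$
is negligible. If $i$ is constant, then $\zeta_i^{k_i}D(A,\bk)$ is independent of $k_i$ up to a
negligible error.
\end{lem}

\begin{proof}
Put $\cF=\bigotimes_j\cF_{j,k_j}$, where $k_j=k_{i'}$ for the geometric components $\Gamma_j$
of $\Gamma_{i'}$. Then $D(A,\bk)$ is the alternating trace of Frobenius on $H_c^*(A^\circ,\cF)$.
We first show that
\begin{equation}\label{Betti}
 \sum_a\dim H_c^a(A^\circ,\cF)\leq C^e .
\end{equation}
We use Katz's bound \cite[Theorem 12]{Ka}: a closed subscheme of $\mathbb A^N$ defined by $R$
equations of degree at most $b$ has total compactly supported Betti number at most
$3(b+2)^{N+R}$.

Let $F_j$ be the equation of the image of $\Gamma_j$, and let $G_j$ be the corresponding form
$G_{i'}$. Over $A^\circ$ a subdivisor of $Z_j(z)$ is a monic factor $p_j$ of the polynomial
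$F_j(z)/m_j$, where $m_j$ is fixed. The sheaf $\chi^{(k_j)}$ is the quadratic Kummer sheaf of
the resultant $\Res(p_j,G_j(z))$. Write $p_j=g_jh_j^2$ with $g_j$ monic and squarefree, and
stratify by the degrees of the $g_j$. There are $O(e^n)$ strata. Up to a universal
homeomorphism, $g_j$ and $h_j$ can be used as coordinates on a stratum.

The square roots of $G_j(z)$ modulo $g_j$ form a finite \'etale cover of the stratum, on which
the resultant is a square. So it suffices to bound the Betti numbers of this cover. Express the
conditions that $z$ is primitive and that $g_j$ is squarefree by B\'ezout identities, with
degree bounds that make the coefficients unique. Introduce the quotients in all divisibility
conditions as further unknowns. The cover is then defined by at most $Ce$ equations of degree
at most $C$ in at most $Ce$ variables. This proves \eqref{Betti}.

If $i$ is not constant, then by \eqref{Young} the sheaf $\cF$ is geometrically a sum of
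standard sheaves of depth at least $\eta e/2$. By Theorem \ref{Vanishing},
$H_c^{2d-m}(A^\circ,\cF)=0$ for $\kappa(m+1)\leq\eta e/4$. The eigenvalues of Frobenius on
$H_c^a$ have absolute value at most $q^{a/2}$ \cite{De}. With \eqref{Betti} this shows that
$D(A,\bk)$ is negligible.

Let $i$ be constant. Multiplication by $\zeta_i^{k_i}$ replaces $\chi_i$ by the trivial
character. By \eqref{Young}, the sheaf for $k_i=\lceil\eta e/2\rceil$ is then a direct summand
of $\cF$, compatibly with Frobenius. The complement is geometrically a sum of standard sheaves
of depth at least $\eta e/2$. Its contribution is negligible for the same reason.
\end{proof}

We now insert local weights. Trivialize $\cO(e)$ at each place, using $t^e$ at $\infty$. Then
$z$ gives a vector $z_v\in\cO_v^2$. Put $\nu_v=\ord_vF(z)$, and give $\cO_v^2$ measure $1$.

For $v\in\Sigma$ let $\sigma_v$ be a function on the vectors $z_v$ with $\nu_v<\infty$, equal
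to zero on the non-primitive ones. Assume that $\sigma_v=O(1+\nu_v)$, and that $\sigma_v$
depends only on $z_v$ modulo $v^{\nu_v+b_0}$, for a fixed $b_0\geq1$.

For $v\notin\Sigma$ let real numbers $w_v(a,\nu)$ be given for $\nu\geq1$ and $0\leq a\leq\nu$.
Assume that
\[
 w_v(a,\nu)=w_v(\nu-a,\nu),\qquad|w_v(a,\nu)-1|\leq q_v^{-1/2}.
\]
Define a polynomial $W_v$ in variables $T_i$ as follows. Put $W_v=0$ if $z_v$ is not primitive,
and $W_v=1$ if $\nu_v=0$. In the remaining case $\ell(z)$ vanishes at exactly one point over
$v$. This point has degree one over $v$ and lies on some $\Gamma_i$. Put $T=T_i^{\deg v/c_i}$
and
\[
 W_v=\sum_{a=0}^{\nu_v}w_v(a,\nu_v)T^a\quad\text{or}\quad W_v=\sum_{a=0}^{\nu_v}(-T)^a,
\]
according as the value $\chi_v$ of $\chi$ at that point is $1$ or $-1$. Let $\sigma_v$ be the
value of $W_v$ when all $T_i=1$.

The product
\[
 \mathfrak E=\prod_iL^\Sigma(\chi_i)^*\
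 \prod_{v\notin\Sigma}\Bigl(\prod_iL_v(1,\chi_i)^{-1}\int_{\cO_v^2}\sigma_v\Bigr)
\]
converges absolutely, as will be seen below. Here $L^\Sigma$ is the partial $L$-function. By
Hilbert reciprocity, the value of $\chi_i$ on the part of $Z(z)$ on $\Gamma_i$ equals
\[
 \varepsilon_i=\prod_{w\mid\Sigma}(\delta_i,\ z_0-a_iz_1)_w\in\{\pm1\},
\]
where $w$ runs over the places of $K_i$ above $\Sigma$. For given $e$ this is a function of
$(z_v)_{v\in\Sigma}$.

\begin{prop}\label{Sum}
Let $S(e)$ be the sum of $\prod_v\sigma_v(z_v)$ over all $z\in V_e^2(\Fq)$ with $F(z)\neq0$.
Then
\[
 q^{-2e-2}S(e)=e^r\,\mathfrak E\prod_{i\in I_0}n_i
 \int_{\prod_\Sigma\cO_v^2}\ \prod_{v\in\Sigma}\sigma_v\prod_{i\in I_1}(1+\varepsilon_i)
 \ +O(e^{r-1}).
\]
\end{prop}

\begin{proof}
Partition the primitive $z$ into their classes $A$ modulo $\fm=\sum_\Sigma(\nu_v+b_0)v$. These
classes are admissible, and $\prod_\Sigma\sigma_v$, $N_i$ and $\varepsilon_i$ are constant on
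each. Since $F$ is separable, the primitive $z_v$ with $\nu_v\geq\nu$ have measure
$O(q_v^{-\nu})$. Also $\prod_v\sigma_v=O(C^e)$. So the classes with $\mu>\eta e/8$ contribute
$O(C^eq^{2e-\epsilon e})$ in total.

Fix a class $A$ with $\mu\leq\eta e/8$, and put $y=\eta e/8$. Write
\[
 \sum_{z\in A(\Fq)}\prod_{v\notin\Sigma}W_v=\sum_\bk S_\bk T^\bk,\qquad
 E(T)=\prod_{v\notin\Sigma}\int_{\cO_v^2}W_v=\sum_\bk E_\bk T^\bk .
\]
We have to evaluate $\sum_\bk S_\bk$.

\smallskip\noindent\emph{Step 1: truncation.}
Write $W_v-1$ as a sum of terms of three kinds:
\par
(a) $(\chi_vT)^a$ times the indicator of $\{z_v$ primitive, $\nu_v\geq a\}$, for $a\geq1$;
\par
(b) minus the indicator of $\{z_v$ not primitive$\}$;
\par
(c) $\sum_a(w_v(a,\nu)-1)T^a$ times the indicator of $\{z_v$ primitive, $\nu_v=\nu$,
$\chi_v=1\}$, for $\nu\geq1$.
\par\noindent
They depend on $z$ modulo $av$, $v$ and $(\nu+1)v$ respectively. Expand $\prod W_v$, and
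measure the size of a polynomial by the sum of the absolute values of its coefficients. Call a
term of the expansion \emph{long} if the moduli of its factors of kinds (b) and (c) have total
degree greater than $y$.

The total size of the long terms, summed over $A(\Fq)$, is negligible. To see this, let $R$ be
the sum of the places of kind (c) in a term. For each $z$ at most $C^e$ terms are non-zero, and
each has size at most $C^eq^{-\deg R/2}$. This settles the terms with $\deg R\geq y/8$.

If any other long term is non-zero at $z$, there are two cases. In the first, $z_0$ and $z_1$
have a common factor of degree at least $y/2$. In the second, $Z(z)$ contains a divisor $D$ of
degree between $3y/8$ and $y/2$, supported at points of relative degree one over distinct
places of $R$. There are at most $C^eq^{y/8}$ such divisors, and each imposes $\deg D$
independent linear conditions. In both cases $z$ lies in a set of $O(C^eq^{d-y/4})$ points.

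The long terms also contribute only $O(C^eq^{-\epsilon e})$ to $E_\bk$, provided that
$\sum c_ik_i\leq e$. Indeed, a factor of modulus $bv$ has mean size at most $nq_v^{-b}$ if it
is of kind (a), and at most $nbq_v^{-1-b/4}$ otherwise. So the terms whose factors (b) and (c)
have total modulus of degree $y'$ contribute at most $C^{e+y'}q^{-y'/4}$. We sum this over
$y'>y$.

\smallskip\noindent\emph{Step 2: small divisors.}
Put $k_0=\lceil\eta e\rceil$, and note that $N_i\geq e-\mu\geq2k_0$. Suppose that $k_i\leq k_0$
for all $i$. A term that contributes to $T^\bk$ and is not long has modulus of degree at most
$nk_0+y\leq e+1-\mu$. Its mean over $A(\Fq)$ is then exactly its integral. By Step 1,
$S_\bk-q^dE_\bk$ is negligible.

\smallskip\noindent\emph{Step 3: the other divisors.}
The symmetry of the weights shows that replacing $k_i$ by $N_i-k_i$ multiplies $S_\bk$ by
$\varepsilon_i$.

Let $k_0\leq k_i\leq N_i-k_0$. Group the terms by their factors of kind (c). By Step 1 we may
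omit the groups in which these factors have total modulus $\fn$ of degree greater than $y$.
Split each remaining group according to the class $A'$ of $z$ modulo $\fm+\fn$. This class is
admissible, and its modulus has degree at most $\eta e/4$. Its contribution is a linear
combination of sums $D(A',\bk-\mathbf a)$ with $0\leq a_{i'}\leq y$. The coefficients do not
depend on $\bk$ and have total size at most $C^e$. Each $z$ occurs in at most $C^e$ groups.

So Lemma \ref{Middle} applies. In this range $S_\bk$ is negligible if $i$ is not constant. If
$i$ is constant, $\zeta_i^{k_i}S_\bk$ is independent of $k_i$ up to a negligible error.

\smallskip\noindent\emph{Step 4: the main term.}
Define a linear form $\Theta_i$ on power series $\sum u_kT_i^k$ by
\[
 \Theta_i=\begin{cases}
 (1+\varepsilon_i)\sum_{k<k_0}u_k&\text{if $i$ is not constant},\\[2pt]
 (1+\varepsilon_i)\bigl(\sum_{k<k_0}u_k+\frac12u_{k_0}\bigr)
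   &\text{if $i\in I_1$ is constant},\\[2pt]
 2\sum_{k<k_0}u_k+(N_i+1-2k_0)u_{k_0}&\text{if }i\in I_0.
 \end{cases}
\]
In the second case $\varepsilon_i=(-1)^{N_i}$. Apply Step 3 to each $i$ in turn, and then Step
2. We find that $\sum_\bk S_\bk=q^d(\bigotimes_i\Theta_i)(E)$ up to a negligible error.

Write $L^\Sigma(s,\chi_i)=L_i(T_i)$ with $T_i=q^{c_i(1-s)}$. On the polydisc
$|T_i|\leq q^{1/4}$ the factors at $v$ of $E$ and of $\prod L_i(T_i)$ have ratio
$1+O(q_v^{-5/4})$. So $E$ is the product of $\prod L_i(T_i)$ and a function holomorphic on the
polydisc. In particular $\mathfrak E$ converges.

In the three cases above, respectively, $L_i$ has no pole in that disc, a simple pole at $-1$,
and a simple pole at $1$. Expand in partial fractions in each variable. For $i\in I_1$ the form
$\Theta_i$ is $1+\varepsilon_i$ times evaluation at $1$, up to an error exponentially small in
$e$. For $i\in I_0$ it takes the value $N_i+1$ on $1/(1-T_i)$, and is bounded on the
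holomorphic part. Finally, $c_iN_i=n_ie+O(\mu)$ and $1-T_i\sim c_i(1-q^{1-s})$ as $s\to1$.
Therefore
\[
 q^{-d}\sum_\bk S_\bk=e^r\,\mathfrak E\prod_{I_0}n_i\prod_{I_1}(1+\varepsilon_i)
 +O(\mu e^{r-1}).
\]
Multiply by $\prod_\Sigma\sigma_v$ and sum over the classes $A$. The function
$\mu\prod_\Sigma|\sigma_v|$ is integrable, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Fibres}]
For $z_v$ primitive let $\sigma_v(z_v)$ be the integral of $\Phi_v$ over the $K_v$-points of
the corresponding fibre, divided by $1+q_v^{-1}$. Here $\Phi_v=1$ for $v\notin\Sigma$. Then
\[
 \tau_x(\Phi)=\tau_0\prod_v\sigma_v,\qquad\tau_0=q\,\zeta_K^*/\zeta_K(2).
\]
Let us check that the $\sigma_v$ have the required form.

Let $v\in\Sigma$. Near each point of the compact set $X(K_v)$ there are analytic coordinates in
which $\pi$ is either a coordinate function or a non-degenerate binary quadratic form, while
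$\Phi_v$ and the density of the measure are constant. Both assumptions on $\sigma_v$ follow.

Let $v\notin\Sigma$ and $\nu=\nu_v>0$. The minimal resolution of the conic over $\cO_v$ is
crepant, and its special fibre is a chain of $\nu+1$ lines. The volume is $q_v^{-1}$ times the
number of smooth rational points of this chain. If $\chi_v=-1$, then Frobenius reverses the
chain and $\sigma_v=(1+(-1)^\nu)/2$. If $\chi_v=1$, we get the weights
$w_v(a,\nu)=q_v/(q_v+1)$ for $a=0,\nu$, and $(q_v-1)/(q_v+1)$ for the other $a$.

So Proposition \ref{Sum} applies, and $\sum_{\deg x=e}\tau_x(\Phi)=\tau_0S(e)/(q-1)$. Expand
$\prod_{I_1}(1+\varepsilon_i)$ as a sum over $J\subset I_1$. Writing local invariants as signs,
we have
\[
 \prod_{i\in J}\varepsilon_i=\prod_{v\in\Sigma}(\delta_J,z_1)_v\,\operatorname{inv}_v\cA_J(x).
\]
The functions $\sigma_v$ are invariant under multiplication of $z_v$ by units. Hence the
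integral of the term $J$ is zero unless $K(\sqrt{\delta_J})/K$ is unramified at $\Sigma$. In
that case the extension is unramified everywhere, so $\delta_J$ is a constant times a square.
If the constant is not a square, the term is a fixed multiple of $(-1)^e$, because of the
factor $t^e$ at $\infty$.

The remaining $J$ form the group $\cB$. Their sum is $\#\cB$ times the indicator of
orthogonality to all $\cA_J$, $J\in\cB$. Here we use that for $v\notin\Sigma$ these classes
vanish on soluble fibres, since solubility forces $\chi_v^{\nu_v}=1$.

By Fubini's theorem
\[
 \int_{\cO_v^2}\sigma_v=\frac{(1-q_v^{-1})^2}{1-q_v^{-2}}\int_{X(K_v)}\Phi_v\,d\omega_v ,
\]
and the same identity holds with a function of $x$ inserted on both sides. The denominators
give the factor $\zeta_K(2)$. Since $\tau_0\zeta_K(2)q^2/(q-1)=q^2(\zeta_K^*)^2$, the terms
$J\in\cB$ add up to $2c(\Phi)e^r$.
\end{proof}

\section{Proofs of Theorems \ref{Chatelet} and \ref{MainThm}}\label{sMain}

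Let $X_x$ be a smooth fibre with $\deg x=e$. Let $N_x(h)$ be the sum of $\Phi(P)$ over the
$P\in X_x(K)$ with $h(P)-2e=h$. Thus $h$ is now the height for $\omega_{X/\P^1}^{-1}$. Put
\[
 \bar N_x(h)=q^{-h}N_x(h)+q^{-h-1}N_x(h+1).
\]

\begin{lem}\label{Conic}
There is $\gamma_0=\gamma_0(X)$ such that
$\bar N_x(h)=\tau_x(\Phi)+O(q^{\gamma_0e-h/2})$, uniformly in $x$ and $h\geq0$.
\end{lem}

\begin{proof}
If $X_x(K)=\emptyset$, both $\bar N_x(h)$ and $\tau_x(\Phi)$ vanish, by the Hasse principle.
So assume that $X_x(K)\neq\emptyset$.

Fix a plane equation for the generic fibre of $\pi$. Write $\omega_{X/\P^1}^{-1}$ as a
difference of two very ample line bundles of even degree on the fibres. On the generic fibre,
bases of their sections are given by two families of ternary forms with coefficients in
$\Fq[t,x]$. Neither family has a common zero on the conic. These data specialize to all but
finitely many $x$. For each exceptional $x$ we choose such data separately.

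The equation of $X_x$ has coefficients of degree $O(e)$ in $t$. By \cite{Pr} it has a
non-trivial zero of degree $O(e)$. Projection from this zero gives an isomorphism
$\psi\colon\P^1_K\to X_x$ with coefficients of degree $O(e)$. The two families become families
of binary forms without common zeros, again with coefficients of degree $O(e)$. Their
resultants have degree $O(e)$ as well.

It follows that there is an effective divisor $\fn$ of degree $O(e)$ with the following
property. The class of $y\in\P^1(K)$ modulo $\fn$ determines $\Phi(\psi(y))$, and it determines
the ratio at every place between the metric pulled back by $\psi$ and the standard one. On each
class the height of $\psi(y)$ is $2\deg y+b$, with $b=O(e)$. All these bounds are of the form
$\gamma_1e+O(1)$, where $\gamma_1$ depends only on $X$.

By M\"obius inversion, a class contains $\tau'q^{2m}+O(q^{m+2\deg\fn})$ points of degree $m$.
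Here $\tau'$ is its standard Tamagawa measure. Its measure for $\tau_x$ is $q^{-b}\tau'$.
Exactly one of $h$ and $h+1$ has the form $2m+b$. Summing over the $q^{O(e)}$ classes gives the
lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Chatelet}]
Take $\Phi=1$, and from now on omit from $N_x$ the points with $y_0=0$. (There are none, as $a$
is not a square.) Enlarge $\Sigma$ so that outside $\Sigma$ the model is given by the equation
of $X$, with $a$ a unit.

Let $\sigma_v^+$ be the local weights of Section \ref{sFibres} given by $\sigma_v^+=1+\nu_v$
for $v\in\Sigma$ and by $w_v(a,\nu)=1+q_v^{-1/2}$ for $v\notin\Sigma$. Put
$M(x)=\prod_v\sigma_v^+$. By Proposition \ref{Sum},
\begin{equation}\label{Mbound}
 \sum_{\deg x=e}M(x)\ll q^{2e}(1+e)^r.
\end{equation}
We claim that, uniformly in $x$ and $h$,
\begin{equation}\label{toric}
 \bar N_x(h)=\tau_x(1)+O\bigl(M(x)q^{-h/4}\bigr).
\end{equation}

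We may assume that $X_x(K)\neq\emptyset$. The choice of a point identifies $X_x\cap U$ with the
norm one torus $\bT$ of $K'=K(\sqrt a)$. This torus acts on $X$, and $\omega_{X/\P^1}^{-1}$ is
the line bundle of the invariant curve $y_0=0$. The corresponding local heights $H_v$ are
invariant under an open compact subgroup $\mathbf K\subset\bT(\bA)$. This subgroup does not
depend on $x$, and it is maximal outside $\Sigma$. The group
$\bT(K)\backslash\bT(\bA)/\mathbf K$ is finite. By orthogonality of its characters $\theta$,
the series $\sum_hN_x(h)q^{-hs}$ is a fixed multiple of
\[
 \sum_\theta\prod_v\int_{\bT(K_v)}\theta_vH_v^{-s}.
\]

We estimate the factors for $\Re s\geq3/4$, giving volume $1$ to the maximal compact subgroups.
Let $v\notin\Sigma$. If $v$ is inert in $K'$, then $\nu_v$ is even and the factor equals
$1=\sigma_v^+$. If $v$ splits, the fibre is $uu'=f(z)$ and $H_v=\max(1,|u|_v,|u'|_v)$. Up to a
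constant of absolute value $1$, the factor is
\[
 \sum_{b=0}^{\nu_v}\vartheta^b+\sum_{b\geq1}(\vartheta^{-b}+\vartheta^{\nu_v+b})q_v^{-bs},
\]
where $\vartheta$ is the value of $\theta_v$ on a uniformizer. The ratio of this expression to
the same expression for $\nu_v=0$ is holomorphic. For $q\geq q_0$ it has absolute value at most
$\sigma_v^+$. For $v\in\Sigma$ the same computation, up to bounded factors, shows that the
local integral is holomorphic and $O(1+\nu_v)$.

The product over $v\notin\Sigma$ of the factors with $\nu_v=0$ does not depend on $x$. Up to a
factor holomorphic for $\Re s>1/2$, it is the $L$-function of the Hecke character
$u\mapsto\theta(u/\bar u)$ of $K'$. This character is trivial on the id\`eles of $K$. So the
only possible poles in $\Re s\geq3/4$ are simple ones at $q^{1-s}=\pm1$.

Moving the contour to $\Re s=3/4$ gives
\[
 q^{-h}N_x(h)=c_++(-1)^hc_-+O\bigl(M(x)q^{-h/4}\bigr).
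\]
Letting $h\to\infty$ and comparing with Lemma \ref{Conic}, we find $2c_+=\tau_x(1)$. This
proves \eqref{toric}.

The function $h(P)-2e(P)$ is bounded below on $U(K)$. Hence
\[
 \frac{N(h)}{q^h}+\frac{N(h+1)}{q^{h+1}}
 =\sum_{e\leq h/2+O(1)}q^{-2e}\sum_{\deg x=e}\bar N_x(h-2e).
\]
By \eqref{Mbound} the errors in \eqref{toric} add up to $O(h^r)$. By Theorem \ref{Fibres} the
main terms add up to $2c(1)(h/2)^{r+1}/(r+1)+O(h^r)$. Since $\rho=r+2$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Put $\gamma=2\gamma_0+4$, and let $h\geq\gamma e$. For large $e$ all fibres over points of
degree $e$ are smooth, and there are $O(q^{2e})$ of them. By Lemma \ref{Conic},
\[
 \sum_{b\in\{0,1\}}\frac{N_\Phi(e,h+b)}{q^{h+b}}
 =q^{-2e}\sum_{\deg x=e}\bar N_x(h-2e)
 =q^{-2e}\sum_{\deg x=e}\tau_x(\Phi)+O(q^{-e}).
\]
The same estimate holds with $e+1$ in place of $e$. Add the two and apply Theorem \ref{Fibres}.
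The oscillating terms cancel up to $O(e^{r-1})$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Every non-empty open subset of $X(\bA)$ has positive measure. So Theorem \ref{MainThm} shows
that $X(K)$ is dense in the open set $X(\bA)^{\cB}$. We have
$X(K)\subset X(\bA)^{\Br}\subset X(\bA)^{\cB}$. This proves (ii).

If $X(K)\neq\emptyset$, then $c(1)>0$. For large $e$, a proper closed subset of $X$ contains
only $O(q^{2e})$ rational points with $e(P)=e$. Now (i) follows by summing the formula of
Theorem \ref{MainThm} over $h/(2\gamma)\leq e\leq h/\gamma$, where $q^{h+1}\leq B<q^{h+2}$.
\end{proof}

\begin{thebibliography}{DLTT}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers},
Ast\'erisque 100 (1982).

\bibitem[BFG]{BFG} C.~Bernert, L.~Faisant, J.~Glas, \emph{Motivic counting of curves on split
quintic del Pezzo surfaces}, arXiv:2603.27668.

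\bibitem[BBP]{BBP} R.~de la Bret\`eche, T.~Browning, E.~Peyre, \emph{On Manin's conjecture for
a family of Ch\^atelet surfaces}, Ann. of Math. 175 (2012).

\bibitem[BMS]{BMS} T.~Browning, L.~Matthiesen, A.~Skorobogatov, \emph{Rational points on
pencils of conics and quadrics with many degenerate fibers}, Ann. of Math. 180 (2014).

\bibitem[CTS]{CTS} J.-L.~Colliot-Th\'el\`ene, A.~Skorobogatov, \emph{The Brauer--Grothendieck
group}, Springer, 2021.

\bibitem[Da]{Da} S.~Daniel, \emph{On the divisor-sum problem for binary forms}, J. Reine Angew.
Math. 507 (1999).

\bibitem[DLTT]{DLTT} R.~Das, B.~Lehmann, S.~Tanimoto, P.~Tosteson, \emph{Homological stability
and Manin's conjecture for rational curves on quartic del Pezzo surfaces}, with an appendix by
W.~Sawin and M.~Shusterman, arXiv:2506.17071.

\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem},
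arXiv:math/0203263.

\bibitem[FLS]{FLS} C.~Frei, D.~Loughran, E.~Sofos, \emph{Rational points of bounded height on
general conic bundle surfaces}, Proc. London Math. Soc. 117 (2018).

\bibitem[FS]{FS} C.~Frei, E.~Sofos, \emph{Generalised divisor sums of binary forms over number
fields}, J. Inst. Math. Jussieu 19 (2020).

\bibitem[HM]{HM} D.~Hast, V.~Matei, \emph{Higher moments of arithmetic functions in short
intervals: a geometric perspective}, Int. Math. Res. Not. (2019).

\bibitem[Ka]{Ka} N.~Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite
Fields Appl. 7 (2001).

\bibitem[KW]{KW} R.~Kiehl, R.~Weissauer, \emph{Weil conjectures, perverse sheaves and $l$-adic
Fourier transform}, Springer, 2001.

\bibitem[LT]{LT} B.~Lehmann, S.~Tanimoto, \emph{Geometric Manin's conjecture in characteristic
$p$}, arXiv:2601.09227.

\bibitem[Pe1]{Pe1} E.~Peyre, \emph{Points de hauteur born\'ee sur les vari\'et\'es de drapeaux
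en caract\'eristique finie}, Acta Arith. 152 (2012).

\bibitem[Pe2]{Pe2} E.~Peyre, \emph{Beyond heights: slopes and distribution of rational points},
in: Arakelov geometry and Diophantine applications, Lecture Notes in Math. 2276, Springer, 2021.

\bibitem[Pr]{Pr} A.~Prestel, \emph{On the size of zeros of quadratic forms over rational
function fields}, J. Reine Angew. Math. 378 (1987).

\bibitem[Sa]{Sa} W.~Sawin, \emph{Square-root cancellation for sums of factorization functions
over short intervals in function fields}, Duke Math. J. 170 (2021).

\bibitem[SGA]{SGA} P.~Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in
Math. 569, Springer, 1977.

\bibitem[Ta1]{Ta1} S.~Tanimoto, \emph{Homological sieve and Manin's conjecture},
arXiv:2605.09896.

\bibitem[Ta2]{Ta2} S.~Tanimoto, \emph{On Manin's conjecture for quartic del Pezzo fibrations},
arXiv:2608.28471.

\end{thebibliography}

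\end{document}
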